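\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\rd}{{\rm d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gt}{\mathrm{G}_2}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fp}{\mathfrak{p}}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
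\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Partial regularity for the Laplacian flow of $\gt$-structures\\ with bounded torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the limits of the Laplacian flow of closed $\gt$-structures on a compact $7$-manifold when the torsion, or equivalently the scalar curvature, stays bounded. No symmetry and no further curvature bound is assumed. At a finite time, the flow converges smoothly on an open set of full measure. It also converges in the Gromov--Hausdorff sense to the completion of this set, whose singular part has finite $3$-dimensional Hausdorff measure. An immortal solution of bounded volume either collapses or subconverges to a compact \emph{torsion-free} $\gt$-space with singularities of the same kind, which is an analogue of the Hamilton--Tian conjecture. The main new ingredient is an indefinite energy for the time derivative of the torsion, which gives a uniform $L^4$ bound on the Ricci curvature.
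\end{abstract}

\tableofcontents

\section{Introduction}

The known compact manifolds with holonomy $\gt$ are all obtained by perturbing a closed $\gt$-structure which is already almost torsion-free. Bryant \cite{Bry06} proposed a geometric flow as a way of starting further from a solution. For this to be useful, one needs to know what the flow converges to when it does not converge smoothly. This article answers that question for flows with bounded torsion.

Recall that a $\gt$-structure on a $7$-manifold $M$ is a positive $3$-form $\varphi$. It determines a metric $g$, an orientation and a dual $4$-form $\psi=*\varphi$. When $\rd\varphi=0$, the full torsion tensor is $T=-\frac12\tau$, where $\tau=\rd^*\varphi$, and the scalar curvature is $-\frac12|\tau|^2$. The structure is torsion-free, so that $\mathrm{Hol}(g)\subseteq\gt$, exactly when $\tau=0$.

\subsection{Laplacian flow}

The \emph{Laplacian flow} of closed $\gt$-structures is
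\begin{equation}\label{eq:flow}
\frac{\partial\varphi_t}{\partial t}=\Delta_{\varphi_t}\varphi_t=\rd\tau_t,\qquad \rd\varphi_t=0.
\end{equation}
On a compact manifold it has a unique short-time solution \cite{BX11}. It preserves the cohomology class of $\varphi_t$, and it is the upward gradient flow of the total volume in that class.

\subsection{Singularities}

Lotay and Wei \cite{LW17} showed that a solution can be continued for as long as
\begin{equation}\label{eq:Lambda}
\Lambda(x,t)=\big(|\Rm|^2+|T|^4+|\nabla T|^2\big)^{1/2}(x,t)
\end{equation}
is bounded. They asked how far a bound on $T$ alone controls the flow. This is a much weaker hypothesis, since $T$ involves only one derivative of $\varphi$.

Under a torsion bound, Chen \cite{Che18} proved non-collapsing and found torsion-free blow-up limits, and He and Yan \cite{HY26} recently proved pseudolocality. The flow is known to extend if, in addition, it comes from a hypersymplectic $4$-manifold \cite{FY18}, or if a component of the Weyl tensor is bounded in $L^p$ for some $p\geq 7/2$ \cite{LLZ26}. To our knowledge, none of this work bounds the dimension of the singular set or identifies a limit space.

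For the Ricci flow with bounded scalar curvature, such a description is a theorem of Bamler \cite{Bam18}: the flow converges away from a set of codimension $4$. In high dimensions singularities do occur in that setting \cite{OAI26}. Bamler's proof relies on Perelman's reduced geometry and on the evolution equation of the scalar curvature. Neither carries over directly to \eqref{eq:flow}, where the evolution of $|T|^2$ involves the Weyl tensor.

\subsection{Long-time behaviour}

Convergence of \eqref{eq:flow} as $t\to\infty$ is known near a torsion-free structure \cite{LW19} and in various symmetric situations. Lotay, S\'a Earp and Saavedra \cite{LSS21} solved the Laplacian flow and coflow explicitly from natural \emph{coclosed} data on contact Calabi--Yau $7$-manifolds. Their solutions collapse after normalising the volume, and they ask whether other flows on these manifolds might instead reach a torsion-free structure.

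For the K\"ahler--Ricci flow on a Fano manifold, where the scalar curvature is bounded, the corresponding statement is the Hamilton--Tian conjecture. It asserts subconvergence to a canonical metric with singularities in codimension $4$, and was proved in \cite{TZ16,CW20,Bam18}. We shall obtain a version of it for closed $\gt$-structures.

\subsection{Outline and main results}

All of our results concern the following setup:
\begin{equation}\label{eq:setup}\tag{S}
\parbox{.88\textwidth}{$\bullet$ $M^7$ is a closed connected manifold, and $\varphi_t$ solves \eqref{eq:flow} for $t\in[0,t_*)$, where $t_*\leq\infty$;\\
$\bullet$ there are constants $K,V$ such that $|\tau_t|\leq K$ and $\Vol(M,g_t)\leq V$ for all $t$;\\
$\bullet$ $\fp:=\langle p_1(M)\cup[\varphi_0],[M]\rangle$.}
\end{equation}
If $t_*<\infty$, the volume bound follows from the torsion bound. We write $\|\cdot\|_p$ for the $L^p$ norm of $g_t$. In \S\ref{sec:integral} we prove the estimate on which everything else rests.

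\begin{thmx}[Integral estimates]\label{thm:A}
In the setup \eqref{eq:setup}, there is a constant $C=C(K,V,|\fp|)$ such that, for all $t\in(0,t_*)$,
\[
\|\Rm\|_2^2+\|\Ric\|_4^2+\|\rd\tau\|_4^2+\|\nabla\rd\tau\|_2+\|\partial_t\tau\|_2\leq C(1+t^{-1}).
\]
\end{thmx}

Since $4>7/2$, this is enough for Cheeger--Colding theory to apply. The limit spaces which arise are of the following kind. Here $\cH^k$ denotes Hausdorff measure.

\begin{definition}\label{dfn:space}
A \emph{$\gt$-space with codimension $4$ singularities} is a compact metric space $X=\cR\sqcup\cS$ with the following properties.
\begin{itemize}
\item[(i)] The open subset $\cR$ is a connected smooth $7$-manifold with a closed $\gt$-structure, and $X$ is the completion of $\cR$ in the induced Riemannian distance.
\item[(ii)] $\cH^3(\cS)<\infty$.
\item[(iii)] Every tangent cone of $X$ is a metric cone, whose metric is induced on an open dense set by a torsion-free $\gt$-structure.
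\item[(iv)] Outside a set of Hausdorff dimension at most $2$, each point of $\cS$ has a tangent cone $\R^3\times\C^2/\Gamma$, where $\R^3$ is associative and $\Gamma\subset\SU(2)$ is finite and non-trivial.
\end{itemize}
We call $X$ \emph{torsion-free} if the $\gt$-structure on $\cR$ is torsion-free.
\end{definition}

After studying the regular set in \S\ref{sec:regular} and the singular set in \S\ref{sec:singular}, we prove our two convergence theorems in \S\ref{sec:analysis}.

\begin{thmx}[Finite-time limits]\label{thm:B}
In the setup \eqref{eq:setup}, suppose that $t_*<\infty$. Let $M_{\rm reg}$ be the set of points of $M$ having a neighbourhood on which $\Lambda$ is bounded up to time $t_*$.
\begin{itemize}
\item[(a)] The open set $M_{\rm reg}$ is connected and has full measure. On it, $\varphi_t$ converges locally smoothly to a closed $\gt$-structure $\varphi_{t_*}$.
\item[(b)] The completion $X$ of $(M_{\rm reg},g_{t_*})$ is a $\gt$-space with codimension $4$ singularities, with $\cR=M_{\rm reg}$.
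\item[(c)] $(M,g_t)\to X$ in the Gromov--Hausdorff sense as $t\to t_*$.
\end{itemize}
\end{thmx}

\begin{thmx}[Infinite-time limits]\label{thm:C}
In the setup \eqref{eq:setup}, suppose that $t_*=\infty$. Then $\|\tau_t\|_2\to0$ and $\|\Rm\|_2^2\to-8\pi^2\fp$, so that $\fp\leq0$. Every sequence $t_i\to\infty$ has a subsequence along which one of the following holds.
\begin{itemize}
\item[(a)] The flow collapses everywhere, that is, $\sup_{x\in M}\Vol\, B_{t_i}(x,1)\to0$.
\item[(b)] $(M,g_{t_i})$ converges in the Gromov--Hausdorff sense to a torsion-free $\gt$-space $X=\cR\sqcup\cS$ with codimension $4$ singularities, and $\varphi_{t_i}$ converges smoothly on $\cR$ modulo diffeomorphisms.
\end{itemize}
If $\fp=0$ in case (b), then $\cR$ is flat and $\dim\cS\leq2$.
\end{thmx}

\begin{remark}
Passing from an $L^4$ Ricci bound to a structure theorem is the strategy of Tian and Zhang \cite{TZ16} for the K\"ahler--Ricci flow in complex dimension at most $3$. Related integral bounds for the $4$-dimensional Ricci flow are due to Simon \cite{Sim20} and Bamler--Zhang \cite{BZ17}. Controlling the curvature of a $\gt$-manifold through $p_1$ is classical \cite[\S10.2]{Joy00}, and \S\ref{sec:singular} adapts arguments of Cheeger--Colding--Tian \cite{CCT02} and Cheeger--Tian \cite{CT05}. The main new points are the energy \eqref{eq:E} and the propagation of regularity along curves in Lemma \ref{lem:most}. The latter replaces pseudolocality, so we do not use \cite{HY26}.
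\end{remark}

\begin{remark}
The Calabi--Yau links considered in \cite{LSS21} have trivial normal bundle in $S^9$, so their first Pontryagin class vanishes. By Theorem \ref{thm:C}, a flow as in \eqref{eq:setup} on such a link can have no non-collapsed infinite-time limit other than one with flat regular part.
\end{remark}

\begin{remark}
We do not claim that $\cS$ is empty in Theorem \ref{thm:B}, and we do not decide whether the cones in Definition \ref{dfn:space}(iv) can appear in finite time. In Theorem \ref{thm:C} we neither exclude collapse nor prove that the limit is independent of the sequence.
\end{remark}

\section{Preliminaries on closed \texorpdfstring{$\gt$}{G2}-structures}

Here we collect the identities and published results that we use. We write $B_t(x,r)$ for a ball of $g_t$, $B_r$ for the Euclidean ball in $\R^7$, and $\omega_7$ for the volume of $B_1$.

\subsection{Torsion, curvature and their evolution}

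The following facts can be found in \cite{Bry06} and \cite[\S\S2--3]{LW17}. A $\gt$-structure splits the $2$-forms as $\Omega^2_7\oplus\Omega^2_{14}$, and every $\alpha\in\Omega^2$ satisfies
\begin{equation}\label{eq:algebra}
\alpha\wedge\varphi=*(2\pi_7\alpha-\pi_{14}\alpha),\qquad
\alpha\wedge\alpha\wedge\varphi=\big(3|\pi_7\alpha|^2-|\alpha|^2\big)\vol,\qquad
|\alpha\wedge\psi|^2=3|\pi_7\alpha|^2.
\end{equation}
If $\varphi$ is closed, then
\begin{equation}\label{eq:torsion}
\rd\psi=\tau\wedge\varphi,\qquad \tau\wedge\psi=0,\qquad \rd^*\tau=0.
\end{equation}
Regard $\Rm=(R_{ij})$ as a matrix of $2$-forms, with $|\Rm|^2=\sum_{i,j}|R_{ij}|^2$. The Bianchi identity for $\gt$-structures, together with the pair symmetry of $\Rm$, gives
\begin{equation}\label{eq:bianchi}
|\pi_7\Rm|\leq C\big(|\nabla\tau|+|\tau|^2\big).
\end{equation}
Along \eqref{eq:flow} we have
\begin{equation}\label{eq:evolution}
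\partial_t\psi=\tfrac13|\tau|^2\psi-*\rd\tau,\qquad \partial_tg=2h,\qquad \partial_t\vol=\tfrac13|\tau|^2\vol.
\end{equation}
The symmetric tensor $h$ is a linear algebraic function of $\rd\tau$, and $h=-\Ric+O(|\tau|^2)$. Hence
\begin{equation}\label{eq:h}
|h|\leq C|\rd\tau|\leq C\Lambda,\qquad |\nabla h|\leq C\big(|\nabla\rd\tau|+|\tau||\rd\tau|\big),\qquad |\Ric|\leq C\big(|\rd\tau|+|\tau|^2\big).
\end{equation}

We need two analytic results about the flow. The first is the local derivative estimate.

\begin{theorem}[{\cite[\S4]{LW17}}]\label{thm:shi}
Suppose that a solution of \eqref{eq:flow} satisfies $\Lambda\leq Q$ on $U\times[s,s+Q^{-1}]$, where the open set $U$ contains $B_s(x,r)$ as a relatively compact subset. Then, for each $k$,
\[
|\nabla^k\Rm|+|\nabla^{k+1}T|\leq C(Q,r,k)\quad\text{on } B_s(x,r/2)\times\big[s+\tfrac12Q^{-1},\,s+Q^{-1}\big].
\]
\end{theorem}

The second is Chen's non-collapsing theorem. It is stated relative to an upper bound on the scalar curvature, which is automatic for closed $\gt$-structures.

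\begin{theorem}[{\cite[\S4]{Che18}}]\label{thm:chen}
In the setup \eqref{eq:setup} with $t_*<\infty$, there is $\kappa>0$ such that $\Vol\,B_t(x,r)\geq\kappa r^7$ for all $x\in M$, $t<t_*$ and $r\leq1$.
\end{theorem}

\subsection{Manifolds with integral Ricci bounds}

We state the results of this theory for closed $7$-manifolds. They extend the work of Bishop--Gromov, Anderson and Cheeger--Colding \cite{CC97}.

\begin{theorem}[{\cite[Theorem 1.1]{PW97}}]\label{thm:PW}
If $p>7/2$ and $0<r<R$, then
\[
\big(R^{-7}\Vol\,B(x,R)\big)^{1/2p}-\big(r^{-7}\Vol\,B(x,r)\big)^{1/2p}\leq C(p,R)\,\|\Ric\|_p^{1/2}.
\]
\end{theorem}

\begin{theorem}[\cite{Pet97}, {\cite[\S2]{TZ16}}]\label{thm:eps}
There are absolute constants $\eta_1,\theta\in(0,1)$ with the following property. Suppose that
\[
\rho\int_M|\Ric|^4\leq\eta_1\qquad\text{and}\qquad \Vol\,B(x,\rho)\geq(1-\eta_1)\,\omega_7\rho^7.
\]
Then $B(x,\theta\rho)$ carries harmonic coordinates in which $\rho^{-2}g$ and its inverse are bounded in $W^{2,4}$, and hence in $C^{1/5}$, by an absolute constant.
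\end{theorem}

\begin{theorem}[\cite{PW01}, {\cite[\S2]{TZ16}}; see also \cite{CMT24}]\label{thm:CC}
Let $(M_i,g_i,x_i)$ satisfy $\int|\Ric|^4\leq C$ and $\Vol\,B(x,r)\geq\kappa r^7$ for all $x$ and all $r\leq1$. Then a subsequence converges in the pointed Gromov--Hausdorff sense to a length space $X$, and the volume measures converge to $\cH^7$. Moreover:
\begin{itemize}
\item[(a)] Every tangent cone of $X$ is a metric cone, whose unit ball has volume at most $\omega_7$.
\item[(b)] The set $\cR$ of points with tangent cone $\R^7$ is open and dense, and $\cS=X\setminus\cR$ has dimension at most $5$. The $g_i$ converge in $C^{1/5}$ and weakly in $W^{2,4}$ to a Riemannian metric on $\cR$, whose length distance is the restriction of the distance of $X$.
\item[(c)] The set $\cS^k$ of points at which no tangent cone splits off $\R^{k+1}$ has dimension at most $k$.
\end{itemize}
\end{theorem}

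\section{The integral estimates}\label{sec:integral}

In this section $C$ and $c$ denote positive constants depending only on $K$, $V$ and $|\fp|$. We set
\[
w=\partial_t\tau\qquad\text{and}\qquad a(t)=1+\|w\|_2 .
\]
We first bound all the quantities in Theorem \ref{thm:A} by $a$ at a fixed time, and then bound $a$.

\subsection{Metric and curvature}

The class $p_1(M)$ is represented by $\frac1{8\pi^2}\sum_{i,j}R_{ij}\wedge R_{ij}$, and $[\varphi_t]$ is constant. So \eqref{eq:algebra} gives
\begin{equation}\label{eq:CW}
\|\Rm\|_2^2=3\|\pi_7\Rm\|_2^2-8\pi^2\fp .
\end{equation}
Since $\rd^*\tau=0$, the Weitzenb\"ock formula gives
\begin{equation}\label{eq:W1}
\|\nabla\tau\|_2^2\leq C\|\rd\tau\|_2^2+C\int_M|\Rm||\tau|^2\leq C\|\rd\tau\|_2^2+C\|\Rm\|_2\|\tau\|_2 .
\end{equation}
Differentiating the first identity in \eqref{eq:torsion} in time, we also have
\begin{equation}\label{eq:w}
w\wedge\varphi+\tau\wedge\rd\tau=\rd(\partial_t\psi)=-\rd\!*\!\rd\tau+\tfrac13\rd(|\tau|^2\psi).
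\end{equation}

\begin{lemma}\label{lem:fixed}
At each time,
\[
\|\Rm\|_2^2+\|\nabla\tau\|_2^2+\|\pi_7w\|_2^2+\|\rd\tau\|_4^2+\|\nabla\rd\tau\|_2\leq Ca .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:bianchi}, \eqref{eq:CW} and \eqref{eq:W1}, we have $\|\Rm\|_2^2\leq C(1+\|\rd\tau\|_2^2+\|\Rm\|_2)$. Therefore
\begin{equation}\label{eq:first}
\|\Rm\|_2^2+\|\nabla\tau\|_2^2\leq C\big(1+\|\rd\tau\|_2^2\big).
\end{equation}
From \eqref{eq:w} we get $|\rd^*\rd\tau|\leq C(|w|+|\nabla\tau|+1)$, so $\|\rd^*\rd\tau\|_2\leq C(a+\|\rd\tau\|_2)$. On the other hand,
\[
\|\rd\tau\|_2^2=\int_M\langle\tau,\rd^*\rd\tau\rangle\leq C\|\rd^*\rd\tau\|_2 .
\]
It follows that $\|\rd\tau\|_2^2\leq Ca$ and $\|\rd^*\rd\tau\|_2\leq Ca$. Then \eqref{eq:first} bounds the first two terms in the statement.

Differentiating $\tau\wedge\psi=0$ gives $w\wedge\psi=-\tau\wedge\partial_t\psi$. So $|\pi_7w|\leq C(|\rd\tau|+1)$, which bounds the third term.

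Next, we integrate by parts:
\[
\|\rd\tau\|_4^4=\int_M\big\langle\tau,\rd^*(|\rd\tau|^2\rd\tau)\big\rangle\leq C\|\rd\tau\|_4^2\,\|\nabla\rd\tau\|_2 .
\]
Thus $\|\rd\tau\|_4^2\leq C\|\nabla\rd\tau\|_2$. The Weitzenb\"ock formula for the closed form $\rd\tau$ now gives
\[
\|\nabla\rd\tau\|_2^2\leq C\|\rd^*\rd\tau\|_2^2+C\|\Rm\|_2\|\rd\tau\|_4^2\leq Ca^2+Ca^{1/2}\|\nabla\rd\tau\|_2 .
\]
This bounds the last two terms.
\end{proof}

\subsection{The velocity of the torsion}

One would like to differentiate $\|w\|_2^2$ in time. However, the variation of the metric then produces a term of size $\int|\rd\tau||w|^2$, which Lemma \ref{lem:fixed} does not control. We use instead the indefinite energy
\begin{equation}\label{eq:E}
E(t)=-\int_Mw\wedge w\wedge\varphi=\|w\|_2^2-3\|\pi_7w\|_2^2 .
\end{equation}
For $E$, the corresponding term is a multiple of $\int w\wedge w\wedge\rd\tau$, and Stokes' theorem moves the derivative off $\tau$. Nothing is lost by this change, because Lemma \ref{lem:fixed} gives
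\begin{equation}\label{eq:Ea}
\|w\|_2^2-Ca\leq E\leq\|w\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:energy}
We have $E'\leq-\|\rd w\|_2^2+Ca^2$ and $a^3\leq C\big(\|\rd w\|_2^2+1\big)$.
\end{lemma}

\begin{proof}
Since $\partial_t\varphi=\rd\tau$ and $\partial_t\rd\tau=\rd w$, differentiating \eqref{eq:w} gives
\[
\partial_tw\wedge\varphi+2w\wedge\rd\tau+\tau\wedge\rd w=\rd(\partial_t^2\psi).
\]
Therefore
\begin{align*}
E'&=-2\int_Mw\wedge\partial_tw\wedge\varphi-\int_Mw\wedge w\wedge\rd\tau\\
&=-2\int_Mw\wedge\rd(\partial_t^2\psi)+3\int_Mw\wedge w\wedge\rd\tau+2\int_Mw\wedge\tau\wedge\rd w\\
&=2\int_M\rd w\wedge\partial_t^2\psi-4\int_Mw\wedge\tau\wedge\rd w ,
\end{align*}
where the last line uses Stokes' theorem twice. By \eqref{eq:evolution} and \eqref{eq:h},
\[
|\partial_t^2\psi+*\rd w|\leq C\big(|\rd\tau|^2+|w|+1\big).
\]
By Lemma \ref{lem:fixed}, the right-hand side has $L^2$ norm at most $Ca$. Hence $E'\leq-2\|\rd w\|_2^2+Ca\|\rd w\|_2$, which implies the first claim.

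For the second claim, we substitute \eqref{eq:w} into \eqref{eq:E} and use $\|\rd\tau\|_2^2\leq Ca$:
\[
E=\int_M\rd w\wedge\partial_t\psi+\int_Mw\wedge\tau\wedge\rd\tau\leq C\big(\|\rd w\|_2+a\big)a^{1/2}.
\]
With \eqref{eq:Ea}, this gives $a^2\leq Ca^{1/2}\|\rd w\|_2+Ca^{3/2}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:energy}, $E'\leq-ca^3+C$. Since $E\leq a^2$, we have $E'\leq-cE^{3/2}+C$ wherever $E>0$. Comparison with the corresponding ODE gives $E\leq C(1+t^{-2})$. Then $a\leq C(1+t^{-1})$ by \eqref{eq:Ea}, and the result follows from Lemma \ref{lem:fixed} and \eqref{eq:h}.
\end{proof}

\section{The regular set}\label{sec:regular}

From now on, constants may depend on the solution, but not on the point, the time or the scale. By Theorem \ref{thm:A}, \eqref{eq:h} and smoothness near $t=0$, there is $C_0$ such that
\begin{equation}\label{eq:bounds}
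\|\Rm\|_2+\|\Ric\|_4+\|h\|_4+\|\nabla h\|_2\leq C_0\quad\text{on }[0,t_*).
\end{equation}
The aim of this section is to show that a region which is almost Euclidean at one time has bounded curvature for a definite interval of time.

\subsection{Propagating Euclidean charts}

Fix $\eta=\eta_1/100$, and fix $r_0\leq1$ with $r_0C_0^4\leq\eta_1$.

\begin{definition}
A \emph{Euclidean chart} of radius $r\leq r_0$ at $(x,t)$ is an embedding $\Phi:B_r\to M$ with $\Phi(0)=x$ and
\[
(1+\eta)^{-2}g_{\R^7}\leq\Phi^*g_t\leq(1+\eta)^2g_{\R^7}.
\]
We let $\fr(x,t)\in(0,r_0]$ be the supremum of the radii of such charts.
\end{definition}

By restricting a chart to a smaller ball, we see that
\begin{equation}\label{eq:lip}
\fr(y,t)\geq\fr(x,t)-2d_t(x,y).
\end{equation}
By Theorem \ref{thm:eps}, there is $c_1\in(0,1)$ such that, for $\rho\leq r_0$,
\begin{equation}\label{eq:eps}
\Vol\,B_t(x,\rho)\geq(1-\eta_1)\,\omega_7\rho^7\quad\Longrightarrow\quad
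\fr(x,t)\geq c_1\rho\ \text{ and }\ \int_{B_t(x,c_1\rho)}|\Rm|^4\leq C\rho^{-1}.
\end{equation}
Conversely, if there is a Euclidean chart of radius $r$ at $(x,t)$, then the hypothesis of \eqref{eq:eps} holds with $\rho=r/2$.

We have no pointwise bound on $\partial_tg$, but \eqref{eq:bounds} controls the lengths of most curves.

\begin{lemma}\label{lem:most}
For each $\epsilon>0$ there is $\delta>0$ with the following property. Let $\Phi$ be a Euclidean chart of radius $r$ at time $t$, and let $s\in[0,t_*)$ satisfy $|s-t|\leq\delta r^{5/2}$. Then $\fr(\Phi(u),s)\geq c_1r/4$ for all $u\in B_{r/4}$ outside a set of Lebesgue measure at most $\epsilon r^7$.
\end{lemma}

\begin{proof}
Identify $B_r$ with its image, and let $I$ be the interval between $t$ and $s$. Define a function on $B_r$ by
\[
G=\int_I\big(|h|+2r|\nabla h|\big)\,\rd t',
\]
where the norms are those of $g_{t'}$. By \eqref{eq:evolution}, the measures $\vol_{t'}$ for $t'\in I$ agree with $\vol_t$ up to a factor $e^{\pm K^2\delta}$. H\"older's inequality and \eqref{eq:bounds} then give
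\[
\int_{B_r}G\leq C|s-t|\big(r^{21/4}+r^{9/2}\big)\leq C\delta r^7 .
\]
For $u,v\in B_{r/2}$, let $\gamma(\sigma)=u+\sigma(v-u)$ for $\sigma\in[0,1]$. Call the pair $(u,v)$ \emph{good} if $\int_0^1G(\gamma(\sigma))\,\rd\sigma\leq\eta$. Change variables in $u$ for $\sigma\leq\frac12$ and in $v$ for $\sigma\geq\frac12$. This shows that
\[
\iint\int_0^1G(\gamma(\sigma))\,\rd\sigma\,\rd u\,\rd v\leq Cr^7\int_{B_r}G\leq C\delta r^{14}.
\]
So the pairs which are not good have measure at most $C\delta r^{14}$.

Let $(u,v)$ be good. At any time $t'$ at which $|\gamma'|_{g_{t'}}\leq2r$ along all of $\gamma$, the fundamental theorem of calculus gives
\[
\sup_\gamma|h|\leq\int_0^1\big(|h|+2r|\nabla h|\big)(\gamma(\sigma))\,\rd\sigma .
\]
Since $\big|\partial_{t'}\log|\gamma'|\big|\leq|h|$, a continuity argument starting at time $t$ shows that $\log|\gamma'|$ changes by at most $\eta$ on $I$. Thus $d_s(u,v)\leq(1+3\eta)|u-v|$.

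Put $\rho=r/4$. For $u\in B_{r/4}$ outside a set of measure $C\delta r^7$, the pair $(u,v)$ is good for a proportion at least $1-\eta$ of the points $v$ with $|v-u|<\rho/(1+3\eta)$. For such $u$, and for $\delta$ small,
\[
\Vol\,B_s(u,\rho)\geq e^{-K^2\delta}(1+\eta)^{-7}(1-\eta)(1+3\eta)^{-7}\omega_7\rho^7\geq(1-\eta_1)\,\omega_7\rho^7 .
\]
The lemma now follows from \eqref{eq:eps}.
\end{proof}

For a Euclidean chart $\Phi$ of radius $r$, we call $A=\Phi(B_{c_1r/100})$ its \emph{core}.

\begin{lemma}\label{lem:all}
There is $\delta_0>0$ with the following property. Let $A$ be the core of a Euclidean chart of radius $r$ at time $t$. If $|s-t|\leq\delta_0r^{5/2}$ and $g_s\leq4g_t$ on $A$, then $\fr(\cdot,s)\geq c_1r/8$ on $A$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:most} with $\epsilon<\omega_7(c_1/100)^7$. This gives a point of $A$ at which $\fr(\cdot,s)\geq c_1r/4$. The $g_s$-diameter of $A$ is at most $c_1r/20$, so the claim follows from \eqref{eq:lip}.
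\end{proof}

\subsection{Pointwise curvature bounds}

\begin{prop}\label{prop:curv}
We have $\Lambda\leq C\fr^{-3}$ on $M\times[0,t_*)$.
\end{prop}

\begin{proof}
Suppose not. Then $N=\sup_{M\times[0,t_1]}\Lambda\fr^3$ tends to infinity as $t_1\to t_*$. Choose a point $(x,t)$ with $t\leq t_1$ at which $\Lambda\fr^3\geq N/2$. Put $Q=\Lambda(x,t)$, and let $A$ be the core of a Euclidean chart at $(x,t)$ of radius $r=\fr(x,t)/2$. Then
\[
Qr^3\geq N/16 .
\]
In particular $Q\to\infty$ and $Qr^2\to\infty$. So $t$ stays away from $0$, and $Q^{-1}\leq\delta_0r^{5/2}$ once $N$ is large.

Let $s\in[t-Q^{-1},t]$, and suppose that $\frac14g_t\leq g_{s'}\leq4g_t$ on $A$ for all $s'\in[s,t]$. By Lemma \ref{lem:all} and the definition of $N$,
\[
\Lambda\leq N(8/c_1r)^3\leq CQ\quad\text{on }A\times[s,t].
\]
Since $|\partial_tg|\leq C\Lambda$, a continuity argument shows that this bound holds on $A\times[t-cQ^{-1},t]$, for some fixed $c>0$.

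Now rescale the flow parabolically so that $\Lambda(x,t)=1$. Since $Qr^2\to\infty$, the set $A$ contains balls about $x$ of radius tending to infinity. By Theorem \ref{thm:shi}, $|\nabla\Rm|$ and $|\nabla^2T|$ are uniformly bounded on the rescaled unit ball at time $t$. On this ball $|T|\leq CQ^{-1/2}\to0$, so $|\nabla T|(x,t)\to0$ by interpolation along geodesics.

By \eqref{eq:eps}, the integral of $|\Rm|^4$ over the rescaled unit ball is at most $CQ^{-1/2}r^{-1}$, which tends to $0$. The ball lies in a Euclidean chart and $|\nabla\Rm|$ is bounded on it, so $|\Rm|(x,t)\to0$. This contradicts $\Lambda(x,t)=1$.
\end{proof}

\begin{cor}\label{cor:persist}
There are $\delta,c>0$ with the following property. If $\fr(x,t)>r$ and $s\in[0,t_*)$ satisfies $|s-t|\leq\delta r^3$, then on $B_t(x,cr)$ we have
\[
\tfrac14g_t\leq g_s\leq4g_t,\qquad \fr(\cdot,s)\geq cr,\qquad \Lambda(\cdot,s)\leq Cr^{-3}.
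\]
If $s$ is also bounded away from $0$, then each covariant derivative of $\Rm$ and $T$ is bounded there at time $s$, by a constant depending on $r$ and on its order.
\end{cor}

\begin{proof}
Let $A$ be the core of a Euclidean chart of radius $r$ at $(x,t)$. For as long as the first inequality holds on $A$, Lemma \ref{lem:all} gives the second and Proposition \ref{prop:curv} gives the third. So $|\partial_tg|\leq Cr^{-3}$ on $A$, and the first inequality persists for a time $\delta r^3$ in both directions. The last statement follows from Theorem \ref{thm:shi}, after decreasing $\delta$ and $c$.
\end{proof}

\section{The singular set}\label{sec:singular}

Throughout this section, $t_i\to t_*$ is a sequence of times such that, for some $\kappa>0$,
\begin{equation}\label{eq:noncollapsed}
\Vol\,B_{t_i}(x,r)\geq\kappa r^7\quad\text{for all }x\in M\text{ and }r\leq1.
\end{equation}
As the volume is bounded, so is the diameter of $g_{t_i}$. By \eqref{eq:bounds} and Theorem \ref{thm:CC}, we may pass to a subsequence along which $(M,g_{t_i})$ converges to a compact space $X=\cR\sqcup\cS$. We may also assume that the measures $|\Rm|^2\vol_{t_i}$ converge weakly to a finite measure $\mu$ on $X$.

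\subsection{Tangent cones}

Let $\mathcal C$ be the class of pointed limits of $(M,\lambda_j^2g_{t_{i_j}},x_j)$ with $\lambda_j\to\infty$. By a diagonal argument, $\mathcal C$ contains all tangent cones of $X$, and all tangent cones of members of $\mathcal C$. Along such a rescaled sequence, $\|\Ric\|_4\to0$ and $\sup|T|\to0$. In particular, Theorem \ref{thm:CC} applies to each $Y\in\mathcal C$.

\begin{lemma}\label{lem:tf}
On the regular set of any $Y\in\mathcal C$, the metric is smooth and is induced by a torsion-free $\gt$-structure. After passing to a subsequence, the rescaled metrics converge there strongly in $W^{2,4}_{\rm loc}$, and the rescaled $3$-forms converge locally uniformly.
\end{lemma}

\begin{proof}
We work in harmonic coordinates, in which $g^{kl}\partial_k\partial_lg=-2\Ric+q(g,\partial g)$, with $q$ quadratic in $\partial g$. In dimension $7$ the embedding $W^{1,4}\subset L^8$ is compact, so the right-hand side converges strongly in $L^4$. Elliptic estimates then give strong convergence in $W^{2,4}_{\rm loc}$, and the limit is smooth and Ricci-flat.

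The $3$-forms have constant norm and their covariant derivatives tend to zero. They are therefore bounded in $W^{1,8}$, and they subconverge uniformly to a parallel positive $3$-form which induces the limit metric.
\end{proof}

\begin{lemma}\label{lem:cones}
Let $Y=\R^k\times C(Z)$ be a cone in $\mathcal C$. If $k\geq4$, then $Y=\R^7$. If $k=3$ and $Y\neq\R^7$, then $Y=\R^3\times\C^2/\Gamma$ as in Definition \ref{dfn:space}(iv), and $|\Gamma|\leq\omega_7/\kappa$.
\end{lemma}

\begin{proof}
We argue by descending induction on $k$, the case $k=7$ being trivial. Let $o$ be the vertex of $C(Z)$. At a point outside $\R^k\times\{o\}$, every tangent cone splits off $\R^{k+1}$, so it is $\R^7$ by induction. Hence $Y$ is smooth outside $\R^k\times\{o\}$, and $Z$ is a closed manifold of dimension $6-k$.

If $k=6$, the singular set is invariant under $\R^6$ and has dimension at most $5$. So it is empty, and the cone $Y$ is $\R^7$. If $k\leq5$, then $Z$ is connected, because the regular set of $Y$ is connected by Theorem \ref{thm:CC}(b).

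Recall that the subgroup of $\gt$ fixing two independent vectors is $\SU(2)$. It fixes the associative $3$-plane containing them, and acts freely on the non-zero vectors orthogonal to that plane. So if $k=4$ or $k=5$, Lemma \ref{lem:tf} shows that $C(Z)\setminus\{o\}$ has trivial holonomy. Then $Z$ is a Riemannian covering of the unit sphere $S^{6-k}$, and the volume bound in Theorem \ref{thm:CC}(a) forces $Y=\R^7$.

If $k=3$, then $C(Z)$ is a Ricci-flat $4$-dimensional cone. So $Z$ has constant curvature $1$, and $Z=S^3/\Gamma$, where $\Gamma$ is the holonomy group of the cone. If $\Gamma$ is non-trivial, the same description of stabilisers shows that $\R^3$ is associative and $\Gamma\subset\SU(2)$. The unit ball of $Y$ has volume $\omega_7/|\Gamma|$, which is at least $\kappa$ by \eqref{eq:noncollapsed}.
\end{proof}

Thus $\cS=\cS^3$, and every point of $\cS\setminus\cS^2$ has a tangent cone $\R^3\times\C^2/\Gamma$.

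\subsection{Concentration of curvature}

\begin{lemma}\label{lem:density}
There is $c=c(\kappa)>0$ such that $\limsup_{r\to0}r^{-3}\mu(B(z,r))\geq c$ for every $z\in\cS\setminus\cS^2$.
\end{lemma}

\begin{proof}
Let $Y=\R^3\times\C^2/\Gamma$, with coordinates $(y,v)$, be a tangent cone at $z$ along scales $r_j\to0$. Choose $i_j$ and $x_j$ so that $(M,\hat g_j,x_j)\to Y$, where $\hat g_j=r_j^{-2}g_{t_{i_j}}$, and so that
\begin{equation}\label{eq:mass}
\int_{B_{\hat g_j}(x_j,6)}|\Rm(\hat g_j)|^2\leq r_j^{-3}\mu\big(B(z,7r_j)\big)+j^{-1}.
\end{equation}
By Lemma \ref{lem:tf}, the set $U=\{|y|<2,\ 1<|v|<4\}\subset Y$ embeds in $M$ in such a way that $\hat g_j\to g_Y$ in $W^{2,4}(U)$ and the $3$-forms converge uniformly.

The functions $y$ and $|v|$ are Lipschitz on $Y$. So there are smooth maps $F_j:B_{\hat g_j}(x_j,6)\to\R^3$ and $\varrho_j:B_{\hat g_j}(x_j,6)\to\R$ with the following properties:
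\begin{itemize}
\item their gradients are uniformly bounded;
\item they converge uniformly to $y$ and $|v|$ under the Gromov--Hausdorff approximations;
\item they equal $y$ and $|v|$ near $\{|y|\leq\frac32,\ 2\leq|v|\leq3\}\subset U$.
\end{itemize}
To construct them, take Lipschitz approximations, smooth them, and patch with the coordinates on $U$.

On $W_j=\{|F_j|<1,\ \varrho_j\leq3\}$, use a cut-off function of $|v|$ to define a metric $g_j'$ which equals $\hat g_j$ where $\varrho_j\leq2$ and equals $g_Y$ where $\varrho_j\geq\frac52$. By the $W^{2,4}$ convergence, this changes $\int_{W_j}|\Rm|^2$ by $o(1)$.

For almost every $y$ with $|y|<1$, the fibre $N_y=W_j\cap F_j^{-1}(y)$ is a compact oriented $4$-manifold with boundary $S^3/\Gamma$. Near the boundary, $TM|_{N_y}$ is the flat bundle $\R^3\oplus T(\C^2/\Gamma)$. Its spin structure there is the one induced by $\SU(2)\subset\gt$, because the $3$-forms converge.

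Let $\widetilde N$ be the corresponding truncation of the minimal resolution of $\C^2/\Gamma$. Give $\R^3\oplus T\widetilde N$ an $\SU(2)$-connection which is the standard flat one near the boundary. By the Gauss--Bonnet formula, its Chern--Weil form $\frac12p_1=-c_2$ has integral $-\chi(\widetilde N)+1/|\Gamma|$. The two bundles glue to a spin bundle over the closed $4$-manifold $N_y\cup\widetilde N$, and $\frac12p_1$ is an integral class for spin bundles. Therefore
\[
\int_{N_y}\tfrac12p_1(g_j')\equiv\pm\frac1{|\Gamma|}\pmod{\mathbb Z}.
\]
Since $|\Gamma|\geq2$, this implies $\int_{N_y}|\Rm(g_j')|^2\geq c/|\Gamma|\geq c\kappa/\omega_7$. By the coarea formula for $F_j$, the left-hand side of \eqref{eq:mass} is at least $c(\kappa)-o(1)$, which proves the lemma.
\end{proof}

\begin{prop}\label{prop:limit}
The limit $X$ is a $\gt$-space with codimension $4$ singularities, and a subsequence of $\varphi_{t_i}$ converges smoothly on $\cR$ modulo diffeomorphisms. Moreover, if $x_i\to z\in\cR$, then $\liminf\fr(x_i,t_i)>0$.
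\end{prop}

\begin{proof}
A small ball about $z\in\cR$ has almost Euclidean volume. So the last claim follows from volume convergence and \eqref{eq:eps}. Corollary \ref{cor:persist} then bounds all derivatives of $\Rm$ and $T$ near $x_i$, and a subsequence of $\varphi_{t_i}$ converges smoothly to a closed $\gt$-structure on $\cR$.

Properties (i), (iii) and (iv) of Definition \ref{dfn:space} follow from Theorem \ref{thm:CC} and Lemmas \ref{lem:tf} and \ref{lem:cones}. Lemma \ref{lem:density} and the Vitali covering lemma give $\cH^3(\cS\setminus\cS^2)\leq C\mu(X)<\infty$. Since $\cH^3(\cS^2)=0$, property (ii) also holds.
\end{proof}

\section{Singularity analysis}\label{sec:analysis}

\subsection{Finite-time limits}

It remains to identify the abstract limit of \S\ref{sec:singular} with the completion of a fixed open subset of $M$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that $\limsup_{t\to t_*}\fr(x,t)>r>0$. Choose $t$ with $\fr(x,t)>r$ and $t_*-t\leq\delta r^3$. By Corollary \ref{cor:persist}, on a fixed neighbourhood of $x$ the metrics are uniformly equivalent, and all derivatives of $\Rm$ and $T$ are bounded, up to time $t_*$. So $x\in M_{\rm reg}$, and integrating \eqref{eq:flow} shows that $\varphi_t$ converges smoothly near $x$.

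Conversely, a local bound on $\Lambda$ gives local smooth convergence by Theorem \ref{thm:shi}, and hence a local lower bound on $\fr$. Thus
\begin{equation}\label{eq:Mreg}
M_{\rm reg}=\Big\{x\in M:\ \limsup_{t\to t_*}\fr(x,t)>0\Big\},
\end{equation}
and $\varphi_t$ converges locally smoothly on $M_{\rm reg}$ to a closed $\gt$-structure $\varphi_{t_*}$.

Let $t_i\to t_*$ be any sequence. By Theorem \ref{thm:chen} it satisfies \eqref{eq:noncollapsed}, so a subsequence converges to a space $X=\cR\sqcup\cS$ as in Proposition \ref{prop:limit}. The Gromov--Hausdorff approximations $M\to X$ are asymptotically equicontinuous on compact subsets of $M_{\rm reg}$. So they subconverge to a map $\iota:M_{\rm reg}\to X$.

Each $x\in M_{\rm reg}$ has a radius $r>0$ such that the balls $B_{t_i}(x,r)$ lie in a fixed compact subset of $M_{\rm reg}$. Hence $\iota$ is injective, and it maps small $g_{t_*}$-balls isometrically onto balls in $\cR$.

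We claim that $\iota$ is onto $\cR$. Let $z\in\cR$, and choose $x_i\to z$ and $r>0$ with $\fr(x_i,t_i)>r$. Fix $s<t_*$ with $t_*-s\leq\delta(cr/2)^3$, where $\delta$ and $c<1$ are as in Corollary \ref{cor:persist}. By that corollary, $\fr(x_i,s)\geq cr$ for large $i$. A subsequence of $x_i$ converges in $M$ to a point $x$, and $\fr(x,s)>cr/2$ by \eqref{eq:lip}. Applying the corollary at $(x,s)$ and using \eqref{eq:Mreg}, we see that $x\in M_{\rm reg}$. Then $d_{t_i}(x_i,x)\to0$, so $\iota(x)=z$.

Thus $\iota$ is a Riemannian isometry from $(M_{\rm reg},g_{t_*})$ onto $\cR$. In particular, $M_{\rm reg}$ is connected and $X$ is its completion. As this does not depend on the sequence $t_i$, parts (b) and (c) follow.

Finally, $\vol_t$ increases pointwise with $t$. By volume convergence,
\[
\Vol(M\setminus M_{\rm reg},g_0)\leq\lim_{i\to\infty}\big(\Vol(M,g_{t_i})-\Vol(M_{\rm reg},g_{t_i})\big)=\cH^7(X)-\cH^7(\cR)=0 .
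\]
This completes the proof of (a).
\end{proof}

\subsection{Infinite-time limits}

Here Theorem \ref{thm:chen} is not available, and we use volume comparison in its place.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By \eqref{eq:evolution}, $\int_0^\infty\|\tau\|_2^2\,\rd t\leq3V$. By Theorem \ref{thm:A}, the derivative of $\|\tau\|_2^2$ is bounded for $t\geq1$. So $\|\tau\|_2\to0$, and hence
\[
\|\rd\tau\|_2^2\leq\|\tau\|_2\,\|\rd^*\rd\tau\|_2\to0 .
\]
Then $\|\nabla\tau\|_2\to0$ by \eqref{eq:W1}, and \eqref{eq:bianchi} and \eqref{eq:CW} give $\|\Rm\|_2^2\to-8\pi^2\fp$. By \eqref{eq:h}, $\|\Ric\|_2\to0$. Interpolating with \eqref{eq:bounds}, we obtain
\begin{equation}\label{eq:ric0}
\|\Ric\|_{15/4}\to0\quad\text{as }t\to\infty .
\end{equation}

Let $t_i\to\infty$, and suppose that (a) fails. After passing to a subsequence, there are points $x_i$ with $\Vol\,B_{t_i}(x_i,1)\geq v>0$. We claim that the diameters of $g_{t_i}$ are bounded. If not, then for any fixed $R>2$ we can find, along a subsequence, points $y_i$ with $d_{t_i}(x_i,y_i)=R$. By Theorem \ref{thm:PW} and \eqref{eq:ric0},
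\[
v\leq\Vol\,B_{t_i}(y_i,R+1)-\Vol\,B_{t_i}(y_i,R-1)\leq\Big(1-\Big(\frac{R-1}{R+1}\Big)^7\Big)V+o(1).
\]
This is false for large $R$, which proves the claim.

Applying Theorem \ref{thm:PW} again, with $R$ larger than all the diameters, gives \eqref{eq:noncollapsed} for large $i$. So Proposition \ref{prop:limit} applies. The limit is torsion-free, since $\|\tau\|_2\to0$ and the convergence on $\cR$ is smooth. This is alternative (b).

If $\fp=0$, then $\mu=0$. So $\cR$ is flat, and $\cS=\cS^2$ by Lemma \ref{lem:density}. Hence $\dim\cS\leq2$.
\end{proof}

\end{document}
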